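\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hc}{\mathbb{H}^2_{\C}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\PU}{{\rm PU}}

\newtheorem{imain}{Theorem}
\renewcommand{\theimain}{\Alph{imain}}
\newtheorem{main}{Theorem}
\newtheorem{question}[main]{Question}
\newtheorem{prop}[main]{Proposition}
\newtheorem{lemma}[main]{Lemma}
\newtheorem{cor}[main]{Corollary}
\newtheorem{defi}[main]{Definition}

\title{On proper actions of complex hyperbolic lattices\\ on Euclidean buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent We prove that there is a cocompact lattice in $\PU(2,1)$ which acts properly, with quasi-isometrically embedded orbits, on a Euclidean building. More precisely, we embed a Deligne--Mostow lattice in $\PGL_6(\Q(\zeta_{12})[t])$ in such a way that the degree of a matrix is comparable to its word length. The building has dimension five and is not locally finite. We deduce similar statements for all commensurable groups and in every residue characteristic.
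\end{abstract}


\section{Introduction}

Let $\Gamma$ be a cocompact lattice in a non-compact simple Lie group $G$. An isometric action of $\Gamma$ on a metric space is \emph{proper} if, for every point $x$ and every $R$, only finitely many elements move $x$ by at most $R$. It is \emph{undistorted} if the orbit maps are quasi-isometric embeddings. Undistorted actions are proper. We are interested in the existence of such actions on Euclidean buildings, for instance on the Bruhat--Tits building of $\PGL_N$ over a field with a discrete valuation.

Superrigidity is an obstruction when $G$ has higher rank~\cite{Margulis}, and when $G$ is ${\rm Sp}(n,1)$ with $n\geq 2$ or $F_4^{-20}$~\cite{Corlette,GS}. In these cases the eigenvalues in a linear representation of $\Gamma$ in characteristic zero are algebraic integers, so all translation lengths on the corresponding building vanish. On the other hand, many lattices in ${\rm SO}(n,1)$ virtually embed in right-angled Coxeter groups~\cite{BHW}, and therefore act properly on finite products of trees. Undistorted actions of surface groups on buildings of higher rank are studied in~\cite{BIPP}.

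The remaining family is $\PU(n,1)$ with $n\geq 2$. Here the torsion-free cocompact lattices are K\"ahler groups, and several restrictions are known. By a theorem of Gromov and Schoen~\cite{GS}, a minimal action of a K\"ahler group on a tree with no invariant point, end or line factors through the fundamental group of a hyperbolic $2$-orbifold. Py~\cite{Py} used this to show that these lattices embed in no Coxeter group and in no right-angled Artin group. Delzant and Py~\cite{DP} showed that they have no geometric action on a CAT(0) cube complex, and Klingler~\cite{Klingler} showed that lattices in non-compact simple $p$-adic groups are not K\"ahler. Margulis asked when superrigidity holds for complex hyperbolic lattices (see~\cite{BFMS}). Fisher~\cite{Fisher} raises the non-Archimedean case of this problem for faithful representations, and asks about discrete actions on locally compact buildings, starting with surface groups. To our knowledge it was not known whether a cocompact lattice in $\PU(n,1)$, $n\geq2$, can act properly on any Euclidean building, locally compact or not. Our first result answers this question.

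\begin{imain}\label{A}
There is a cocompact lattice in $\PU(2,1)$ which has a faithful undistorted action on a Euclidean building of type $\widetilde A_5$.
\end{imain}

The lattice is the Deligne--Mostow lattice with weights $\frac1{12}(7,7,2,2,6)$, and from now on $\Gamma$ denotes this group. Put $\zeta=e^{2\pi i/12}$ and $K=\Q(\zeta)$. The \emph{degree} of a matrix with entries in $K[t]$ is the largest degree of its entries. It is unchanged by multiplication by $K^*$, so it is defined on $\PGL_6(K[t])=\GL_6(K[t])/K^*$. We write $|\cdot|$ for the word length with respect to a finite generating set. Theorem~\ref{A} comes from the following statement.

\begin{imain}\label{B}
There are an injective homomorphism $\rho:\Gamma\to\PGL_6(K[t])$ and constants $c,C>0$ such that
$$c\,|\gamma|-C\ \leq\ \deg\rho(\gamma)\ \leq\ C\,|\gamma|\qquad\mbox{for all }\gamma\in\Gamma.$$
\end{imain}

This property passes to the whole commensurability class.

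\begin{imain}\label{Cc}
Let $\Lambda$ be a group commensurable with $\Gamma$. Then $\Lambda$ embeds in $\GL_N(\Q[t])$, for some $N$, in such a way that its action on the building of $\PGL_N(\Q((1/t)))$ is undistorted. This applies to every arithmetic lattice in $\PU(2,1)$ defined by a Hermitian form on $K^3$, and in particular to the fundamental group of the Cartwright--Steger surface.
\end{imain}

We view $\rho$ as a family of complex representations $\rho_t$. It is constructed so that the composition factors of $\rho_0$ are unitary, while $\rho_1$ has the lattice representation $\Gamma\to\PU(2,1)$ as a quotient. For a long element $\gamma$, the polynomial $\rho_t(\gamma)$ is then exponentially larger at $t=1$ than on a fixed disc around $t=0$. This forces its degree to be large.

The family is obtained from the action of a braid group on the cohomology of a free group. This construction is classical: it appears as Katz's middle convolution~\cite{Katz} and as the Long--Moody construction~\cite{Long}, and we use it in the form given by Dettweiler and Wewers~\cite{DW}. The use of higher direct images to produce non-rigid local systems goes back to Simpson~\cite{Simpson}. Archimedean and non-Archimedean growth in a family of representations were compared, for random products, by Dujardin and Favre~\cite{DF}. The new points here are the family joining the lattice representation to a unitary one, and its use to bound the degree of every element from below.

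A torsion-free subgroup of finite index in $\Gamma$ has cohomological dimension $4$, so $\Gamma$ does not act properly by automorphisms on a Euclidean building of dimension less than $4$. Our building has dimension $5$, and its residue field is infinite. We do not answer the following question.

\begin{question}
Does a cocompact lattice in $\PU(2,1)$ act properly on a Euclidean building of dimension $4$? Does one act properly on a locally finite Euclidean building?
\end{question}

Section~\ref{braid} describes $\Gamma$ as a quotient of a braid group and constructs the family. In Section~\ref{build} we estimate degrees and prove Theorems~\ref{A}, \ref{B} and~\ref{Cc}. Section~\ref{more} contains two variations, on characteristic polynomials and on positive residue characteristic.


\section{Braid group actions on cohomology}\label{braid}

\subsection{The Deligne--Mostow lattice}

{\bf Notations.} We put $q=\zeta^2$. Thus $\zeta^6=-1$, and $-q$ is a primitive cube root of unity. Fix two distinct points $p_1,p_2\in\C$ and put $p_\infty=\infty$. Let $Y$ be the space of unordered pairs $\{x,y\}$ of distinct points of $\C\setminus\{p_1,p_2\}$, and let $B=\pi_1(Y)$.

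\medskip

The space $Y$ is the complement of four curves in ${\rm Sym}^2\PP^1=\PP^2$. They are the conic $D_0=\{x=y\}$ and the three lines $D_1,D_2,D_\infty$, where $D_j$ consists of the pairs containing $p_j$. We choose a meridian $m_j\in B$ of each $D_j$, and put
$$n_0=3,\qquad n_1=n_2=4,\qquad n_\infty=3.$$

Let $\{x,y\}$ be the base point of $Y$. Let $F$ be the fundamental group of $U=\C\setminus\{p_1,p_2,x,y\}$, based near infinity. It is free on standard loops $g_1,g_2,g_3,g_4$ around $p_1,p_2,x,y$. We put $g_\infty=(g_1g_2g_3g_4)^{-1}$. The group $B$ acts on $F$ by the Artin action. Consider the homomorphisms
$$F\to\overline F=\pi_1(\C\setminus\{p_1,p_2\}),\quad f\mapsto\overline f,\qquad\mbox{and}\qquad \nu:F\to\Z,$$
where $\nu(g_1)=\nu(g_2)=0$ and $\nu(g_3)=\nu(g_4)=1$. Both are $B$-invariant. Indeed, an element of $B$ is realized by a compactly supported isotopy of $\C\setminus\{p_1,p_2\}$ whose final map preserves $\{x,y\}$.

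In particular $B$ preserves the character $\chi:F\to\C^*$ defined by
$$\big(\chi(g_1),\chi(g_2),\chi(g_3),\chi(g_4),\chi(g_\infty)\big)=(\zeta^7,\zeta^7,\zeta^2,\zeta^2,\zeta^6).$$
Hence it acts on the three-dimensional space $H^1(F,\chi)$. By definition, $\Gamma$ is the image of $B$ in $\PGL(H^1(F,\chi))$. We use the following case of the theorems of~\cite{DM,Mostow}.

\begin{main}[Deligne--Mostow, Mostow]\label{DMthm}
The action of $B$ on $H^1(F,\chi)$ preserves a Hermitian form of signature $(2,1)$, and $\Gamma$ is a cocompact lattice in $\PU(2,1)$. The quotient $\Gamma\backslash\hc$ is identified with $\PP^2$. The projection $\hc\to\PP^2$ restricts over $Y$ to the covering associated with $\ker(B\to\Gamma)$, and it has ramification index $n_j$ along $D_j$.
\end{main}

Let us recall how the numbers are obtained from the weights $\mu=\frac1{12}(7,7,2,2,6)$. Points are allowed to collide when their total weight is less than $1$, and no set of points has total weight exactly $1$. So $p_1,p_2,p_\infty$ stay distinct, while $x$ and $y$ move freely. The number $(1-\mu_a-\mu_b)^{-1}$ equals $4$ for a collision of $x$ with $p_1$ or $p_2$, and equals $3$ for a collision with $p_\infty$. For the collision of $x$ with $y$ it equals $3/2$. Mostow's half-integral condition allows this value, and it gives the index $3$ once $x$ and $y$ are unordered. This orbifold is also listed as $\mathcal H_2(3,3,4,4)$ in~\cite[Table~1]{Uludag}.

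\begin{cor}\label{kernel}
The kernel of $B\to\Gamma$ is normally generated by the four elements $m_j^{n_j}$.
\end{cor}

\noindent{\it Proof.}
The kernel is the fundamental group of the preimage of $Y$ in $\hc$. This preimage is the complement of a closed analytic curve in a simply connected complex surface. Its fundamental group is therefore normally generated by meridians of the components of that curve. Such a meridian projects to a conjugate of some $m_j^{n_j}$.
\hfill$\Box$


\subsection{Parabolic cohomology}

In this section $R$ is either $K[t]$ or $\C$.

\begin{defi}\label{adm}
An \emph{admissible module} is a free $R$-module $M$ of finite rank with a representation $W:F\to\GL(M)$ such that $W(g_3)=W(g_4)=q\cdot{\rm Id}$, and such that the operators $A_j=W(g_j)$ satisfy
\begin{align*}
(A_j-1)(A_j-\zeta)(A_j-\zeta^7)&=0\qquad(j=1,2),\\
(A_\infty-1)(A_\infty-\zeta^2)(A_\infty-\zeta^6)&=0.
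\end{align*}
\end{defi}

The character $\chi$ is admissible. For any admissible module, $q^{-\nu(f)}W(f)$ depends only on $\overline f$. Hence $W\circ\beta=W$ for all $\beta\in B$.

A cocycle is a map $c:F\to M$ with $c(ff')=c(f)+W(f)c(f')$. It satisfies
\begin{equation}\label{conj}
c(wfw^{-1})=W(w)\,c(f)+\big(1-W(wfw^{-1})\big)\,c(w).
\end{equation}
We call $c$ \emph{parabolic} if $c(f)\in(W(f)-1)M$ for $f=g_1,g_2,g_3,g_4,g_\infty$. By~\eqref{conj}, the same then holds for all conjugates of these elements. For $g_3$ and $g_4$ the condition is automatic, since $q-1$ is invertible. Let $H(M)$ be the module of parabolic cocycles modulo coboundaries. The group $B$ acts $R$-linearly on $H(M)$ by $\beta\cdot c=c\circ\beta^{-1}$. Note that $H(\chi)=H^1(F,\chi)$.

\begin{lemma}\label{exact}
There is an isomorphism of $R$-modules, natural in $M$,
$$H(M)\cong(A_1-1)M\oplus(A_2-1)M\oplus(A_\infty-1)M.$$
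The functor $H$ is exact, and it commutes with the specializations $K[t]\to\C$, $t\mapsto t_0$.
\end{lemma}

\noindent{\it Proof.}
The elements $g_1,g_2,g_3,g_\infty$ form a basis of $F$, so a cocycle may be given arbitrary values on them. Since $q-1$ is invertible, each cohomology class contains exactly one cocycle with $c(g_3)=0$. Evaluating this cocycle at $g_1,g_2,g_\infty$ gives the isomorphism.

The polynomials in Definition~\ref{adm} have distinct roots in $K$. Therefore $(A_j-1)M$ is the image of an idempotent $\pi_j(A_j)$, where $\pi_j$ is a polynomial over $K$ which does not depend on $M$. Taking the image of this idempotent is exact and commutes with base change.
\hfill$\Box$

\begin{prop}\label{descend}
Let $M$ be admissible. Every element of $\ker(B\to\Gamma)$ acts on $H(M)$ as multiplication by a power of $q$.
\end{prop}

\noindent{\it Proof.}
By Corollary~\ref{kernel} it suffices to consider $m_j^{n_j}$. As a mapping class of $U$, the meridian $m_0$ is a half twist exchanging $x$ and $y$. For $j\neq0$, the meridian $m_j$ is a Dehn twist about a curve which encloses exactly two punctures, namely $p_j$ and one of $x,y$.

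In each case we can choose generators $f_1,\dots,f_5$ of $F$, conjugate to the five standard loops in some order and with $f_1\cdots f_5=1$, such that $f_1$ and $f_2$ go around the two punctures involved. For $j\neq0$ we take $f_1$ to go around $p_j$. Up to inversion and an inner automorphism, $m_j$ is the automorphism $T$ which fixes $f_3,f_4,f_5$ and is given by
$$\begin{array}{lll}
T(f_1)=f_1f_2f_1^{-1},& T(f_2)=f_1&\mbox{if }j=0,\\[2pt]
T(f_1)=df_1d^{-1},& T(f_2)=df_2d^{-1},\quad\mbox{where }d=f_1f_2,&\mbox{if }j\neq0.
\end{array}$$
The automorphism $T$ preserves $\nu$ and acts trivially on $\overline F$, so it acts on $H(M)$. Suppose that the inner automorphism above is conjugation by $w$. It acts trivially on $\overline F$, which is free of rank $2$, so $\overline w=1$. Thus $W(w)=q^{\nu(w)}$, and by~\eqref{conj} this inner automorphism acts on $H(M)$ as a power of $q$. It remains to show that $c\circ T^{n_j}=c$ for every parabolic cocycle $c$.

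If $j=0$, composition with $T$ changes the pair $(u,v)=(c(f_1),c(f_2))$ into $((1-q)u+qv,\,u)$. This $2\times2$ matrix has eigenvalues $1$ and $-q$, so it has order $3$.

Now let $j\neq0$. Put $n=n_j$ and $A=W(f_1)$, so that $W(f_2)=q$ and $W(d)=qA$. For $f=f_1,f_2$, formula~\eqref{conj} gives
\begin{equation}\label{twist}
c(T^nf)=(qA)^n\,c(f)+\big(1-W(f)\big)\big(1+qA+\dots+(qA)^{n-1}\big)\,c(d).
\end{equation}
We examine the two components of~\eqref{twist} in $M=(A-1)M\oplus\ker(A-1)$.

On $(A-1)M$ the operator $qA$ is diagonalizable. Its eigenvalues lie in $\{\zeta^3,\zeta^9\}$ if $j=1,2$, and in $\{\zeta^4,\zeta^8\}$ if $j=\infty$. These are $n$-th roots of unity different from $1$. On this summand we therefore have $(qA)^n=1$ and $1+qA+\dots+(qA)^{n-1}=0$. So $c(T^nf)$ and $c(f)$ have the same first component.

The second component of $c(f_1)$ is zero because $c$ is parabolic. By~\eqref{twist}, so is that of $c(T^nf_1)$. Let $v$ be the second component of $c(f_2)$. It is also that of $c(d)$, so the second component of $c(T^nf_2)$ is $q^nv+(1-q^n)v=v$.
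\hfill$\Box$

\medskip

Let $M$ be a complex admissible module of dimension $r$. Write the $5r$ eigenvalues of $W(g_1),\dots,W(g_4),W(g_\infty)$ as $e^{2\pi i\alpha}$ with $0\leq\alpha<1$. We call the numbers $\alpha$ the \emph{exponents} of $M$. The next lemma is a case of the signature formula stated in~\cite[\S2]{DW}, and proved for $r=1$ in~\cite[\S2]{DM}. We include the argument.

\begin{lemma}\label{unitary}
Suppose that $W$ preserves a positive definite Hermitian form on $M$, and that the sum of the exponents is $r$. Then $B$ preserves a positive definite Hermitian form on $H(M)$.
\end{lemma}

\noindent{\it Proof.}
Let $\mathcal W$ be the unitary local system on $U$ defined by $M$. Then $H(M)$ is the image of $H^1_c(U,\mathcal W)$ in $H^1(U,\mathcal W)$, and the cup product defines a Hermitian form on it~\cite[\S\S1--2]{DW}. This form is $B$-invariant, because $B$ acts through orientation preserving homeomorphisms of $U$ lifted to isometries of $\mathcal W$. By $L^2$ Hodge theory on punctured curves~\cite{Zucker}, the square integrable holomorphic $1$-forms with values in $\mathcal W$ inject into $H(M)$. On them the Hermitian form is the $L^2$ inner product, up to a fixed sign. So it suffices to find $\dim H(M)$ independent forms of this kind.

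Let $e$ be the number of non-zero exponents. By Lemma~\ref{exact}, $\dim H(M)=e-2r$. The conclusion is unchanged if $\mathcal W$ is replaced by its complex conjugate. We may thus assume that, near a puncture with local coordinate $z$, there is a multivalued flat frame $(s_a)$ for which the sections $z^{\alpha_a}s_a$ are single valued, the $\alpha_a$ being the exponents at that puncture. These frames extend $\mathcal W\otimes\mathcal O_U$ to a vector bundle $E$ on $\PP^1$. By the residue theorem, $\deg E$ is minus the sum of the exponents, so $\deg E=-r$.

Let $\mathcal F\supset E\otimes\Omega^1_{\PP^1}$ be the bundle generated near each puncture by the forms $z^{\alpha_a-1}s_a\,dz$ for $\alpha_a>0$ and $s_a\,dz$ for $\alpha_a=0$. Its sections are square integrable, and its degree is $-r-2r+e$. The Riemann--Roch theorem gives
$$h^0(\mathcal F)\geq\deg\mathcal F+r=e-2r,$$
as required.
\hfill$\Box$


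\subsection{A polynomial family}\label{family}

Put $\kappa=-2(1+\zeta^2)$. We let $F$ act on $M=K[t]^3$ by $W(g_3)=W(g_4)=q$ and
$$A_1=\begin{pmatrix}\zeta&0&\kappa t\\0&-\zeta&\kappa(1-t)\\0&0&1\end{pmatrix},\qquad
A_2=\begin{pmatrix}\zeta&0&0\\0&-\zeta&0\\1&1&1\end{pmatrix}.$$

\begin{lemma}\label{isadm}
The module $M$ is admissible, and $H(M)$ is free of rank $6$ over $K[t]$.
\end{lemma}

\noindent{\it Proof.}
The matrices $A_1$ and $A_2$ have eigenvalues $1$, $\zeta$ and $-\zeta=\zeta^7$. Their product is
$$A_1A_2=\begin{pmatrix}\zeta^2+\kappa t&\kappa t&\kappa t\\ \kappa(1-t)&\zeta^2+\kappa(1-t)&\kappa(1-t)\\1&1&1\end{pmatrix}.$$
It has the eigenvector $(1,-1,0)$ with eigenvalue $\zeta^2$. Its trace is $2\zeta^2+\kappa+1=-1$ and its determinant is $\zeta^4$. Its other two eigenvalues are therefore $-1$ and $-\zeta^2$. It follows that $A_\infty=\zeta^{-4}(A_1A_2)^{-1}$ has eigenvalues $\zeta^6$, $\zeta^2$ and $1$. By the Cayley--Hamilton theorem, $M$ is admissible. Each $(A_j-1)M$ is a submodule of rank $2$ of a free module over a principal ideal domain, and we conclude by Lemma~\ref{exact}.
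\hfill$\Box$

\medskip

A choice of basis of $H(M)$ gives a homomorphism
$$\widetilde\rho:B\to\GL_6(K[t]).$$
By Proposition~\ref{descend}, it induces a homomorphism $\rho:\Gamma\to\PGL_6(K[t])$. For $t_0\in\C$ we denote the specializations at $t=t_0$ by $M_{t_0}$ and $\widetilde\rho_{t_0}$. By Lemma~\ref{exact}, $\widetilde\rho_{t_0}$ is the representation of $B$ on $H(M_{t_0})$.

\begin{prop}\label{ends}
\begin{enumerate}
\item The representation $H^1(F,\chi)$ of $B$ is a quotient of $\widetilde\rho_1$.
\item The representation $\widetilde\rho_0$ is an extension of two unitary representations.
\end{enumerate}
\end{prop}

\noindent{\it Proof.}
Let $e_1,e_2,e_3$ be the standard basis. For $t=1$ the plane $\langle e_1,e_3\rangle$ is $F$-invariant. Both $A_1$ and $A_2$ act on the quotient by $-\zeta=\zeta^7$, so this quotient is $\chi$. The first assertion follows from the exactness of $H$.

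For $t=0$ the plane $M'=\langle e_2,e_3\rangle$ is $F$-invariant. Let $M''=M_0/M'$. By exactness, it suffices to check the hypotheses of Lemma~\ref{unitary} for $M'$ and $M''$.

On $M''$ both $A_1$ and $A_2$ act by $\zeta$. This is a unitary character with exponents $\frac1{12}(1,1,2,2,6)$, and their sum is $1$.

On $M'$ both $A_1$ and $A_2$ have eigenvalues $1,\zeta^7$. The product $A_1A_2$ has eigenvalues $-1,-\zeta^2$, and $A_\infty$ has eigenvalues $\zeta^2,1$. The sum of the exponents is
$$\tfrac1{12}\big(7+7+(2+2)+(2+2)+2\big)=2=\dim M'.$$
It remains to see that $M'$ is unitary. It is irreducible, since on an invariant line $A_1A_2$ would act by $1$, $-\zeta$ or $\zeta^2$. Choose orthogonal projections $P_1,P_2$ of rank one in $\C^2$ with
$${\rm tr}(P_1P_2)=\tan^2\frac{\pi}{12}=-\frac{(1-\zeta)^2}{(1+\zeta)^2}.$$
This is possible because $0<\tan^2(\pi/12)<1$. The matrices $U_j=1-(1+\zeta)P_j$ are unitary with eigenvalues $1,-\zeta$, and
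$${\rm tr}(U_1U_2)=-2\zeta+(1+\zeta)^2\,{\rm tr}(P_1P_2)=-1-\zeta^2={\rm tr}(A_1A_2|_{M'}).$$
An irreducible pair of $2\times2$ matrices is determined up to conjugacy by the two determinants, the two traces and the trace of the product. Hence $(A_1|_{M'},A_2|_{M'})$ is conjugate to $(U_1,U_2)$. Since $|q|=1$, the module $M'$ is unitary.
\hfill$\Box$


\section{Polynomial families and actions on buildings}\label{build}

\subsection{Applying Bernstein's inequality}

Let $P$ be a matrix with entries in $\C[t]$, let $\|\cdot\|$ be a norm on complex matrices, and let $0<r<1$. The function $t^{-\deg P}P(t)$ is holomorphic on $\{|t|\geq r\}\cup\{\infty\}$. The maximum principle gives Bernstein's inequality
\begin{equation}\label{bern}
\|P(1)\|\leq r^{-\deg P}\max_{|t|=r}\|P(t)\|.
\end{equation}

\begin{main}\label{growth}
Let $G$ be a finitely generated group and let $\theta:G\to\GL_N(\C[t])$ be a homomorphism. Suppose that the composition factors of $\theta_0$ are unitary. Then for every $\varepsilon>0$ there is a constant $L>0$ such that
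$$\log\|\theta_1(g)\|\leq\varepsilon|g|+L\deg\theta(g)+L\qquad\mbox{for all }g\in G.$$
\end{main}

\noindent{\it Proof.}
Let $S$ be the finite symmetric generating set which defines the word length. In a suitable basis, $\theta_0$ is block upper triangular with unitary diagonal blocks. By rescaling the blocks of the basis, we can make the off-diagonal blocks of the finitely many matrices $\theta_0(s)$, $s\in S$, as small as we like. So there is an operator norm $\|\cdot\|'$ with $\|\theta_0(s)\|'<e^\varepsilon$ for all $s\in S$.

By continuity there is $r\in(0,1)$ such that $\|\theta_t(s)\|'\leq e^\varepsilon$ for all $|t|\leq r$ and $s\in S$. Operator norms are submultiplicative, so
$$\|\theta_t(g)\|'\leq e^{\varepsilon|g|}\qquad\mbox{for all }|t|\leq r\mbox{ and }g\in G.$$
Note that $r$ does not depend on $g$. Now~\eqref{bern} gives
$$\log\|\theta_1(g)\|'\leq\varepsilon|g|+\log(1/r)\deg\theta(g).$$
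The result follows because $\|\cdot\|$ and $\|\cdot\|'$ are equivalent.
\hfill$\Box$

\medskip

We recall how degrees are related to buildings (see~\cite[\S6.9 and Chapter~11]{AB}). Let $k$ be a complete discretely valued field with valuation ring $\mathcal O$ and uniformizer $\varpi$. The vertices of the building of $\PGL_N(k)$ are the homothety classes of $\mathcal O$-lattices in $k^N$. Let $x_0$ be the class of $\mathcal O^N$. Every $g\in\GL_N(k)$ lies in a double coset
$$\GL_N(\mathcal O)\,{\rm diag}(\varpi^{-a_1},\dots,\varpi^{-a_N})\,\GL_N(\mathcal O),\qquad a_1\geq\dots\geq a_N.$$
Here $-a_1$ is the smallest valuation of an entry of $g$, and $-\sum a_i$ is the valuation of $\det g$. If $\overline a$ is the mean of the $a_i$, then with the usual normalization of the metric
\begin{equation}\label{dist}
d(x_0,gx_0)=\Big(\sum_i(a_i-\overline a)^2\Big)^{1/2}\geq a_1-\overline a.
\end{equation}
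Take $k=E((1/t))$ for a field $E$, and let $g\in\GL_N(E[t])$. Then $a_1=\deg g$. Moreover $\overline a=0$, because $\det g\in E^*$. Hence
\begin{equation}\label{degdist}
d(x_0,gx_0)\geq\deg g.
\end{equation}
Orbit maps of finitely generated groups are always Lipschitz. To prove that an action is undistorted we therefore only need a linear lower bound on displacements.


\subsection{Applications}

\noindent{\it Proof of Theorem~\ref{B}.}
Let $\rho$ be the homomorphism of Section~\ref{family}. The upper bound holds because the degree is subadditive.

Fix a finite generating set of $B$, and use its image to generate $\Gamma$. Given $\gamma\in\Gamma$, choose a lift $\beta\in B$ with $|\beta|=|\gamma|$. By Theorem~\ref{DMthm}, $\beta$ acts on $H^1(F,\chi)$ by an element $h\in{\rm U}(2,1)$ which represents $\gamma$. By the Cartan decomposition, the logarithm of the standard operator norm of $h$ is a fixed positive multiple of $d(o,\gamma o)$, where $o$ is the origin of $\hc$. Since $\Gamma$ is cocompact, its orbit map to $\hc$ is a quasi-isometry. The first part of Proposition~\ref{ends} thus gives constants $a,b>0$, independent of $\gamma$, with
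$$\log\|\widetilde\rho_1(\beta)\|\geq a|\gamma|-b.$$
By the second part of Proposition~\ref{ends}, we can apply Theorem~\ref{growth} to $\widetilde\rho$. Taking $\varepsilon=a/2$, we obtain
$$\deg\rho(\gamma)=\deg\widetilde\rho(\beta)\geq\frac{a}{2L}\,|\gamma|-\frac{b+L}{L}.$$
In particular the kernel of $\rho$ is finite. A lattice in $\PU(2,1)$ has no non-trivial finite normal subgroup, so $\rho$ is injective.
\hfill$\Box$

\medskip

\noindent{\it Proof of Theorem~\ref{A}.}
The group $\PGL_6(K((1/t)))$ acts faithfully on its building, which has type $\widetilde A_5$. By Theorem~\ref{B} and~\eqref{degdist}, the action of $\Gamma$ through $\rho$ is faithful and undistorted.
\hfill$\Box$

\medskip

\noindent{\it Proof of Theorem~\ref{Cc}.}
Let $\Lambda_0$ be a subgroup of finite index in $\Lambda$ which is identified with a subgroup of finite index in $\Gamma$. The word lengths of $\Lambda$ and of $\Gamma$ are comparable on $\Lambda_0$.

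The adjoint representation embeds $\PGL_6(K[t])$ in $\GL_{36}(K[t])$. The entries of ${\rm Ad}(g)$ are the products of an entry of $g$ with an entry of $g^{-1}$, so $\deg{\rm Ad}(g)\geq\deg g$. A basis of $K$ over $\Q$ gives an embedding $\GL_{36}(K[t])\to\GL_{144}(\Q[t])$ which preserves degrees. Composing with $\rho$, we obtain a faithful representation of $\Lambda_0$ over $\Q[t]$ whose degree has a linear lower bound.

Let $\theta$ be the induced representation of $\Lambda$. It is faithful, and its restriction to $\Lambda_0$ has the previous representation as a diagonal block. So $\deg\theta$ has a linear lower bound on $\Lambda_0$. By subadditivity it has one on each of the finitely many cosets of $\Lambda_0$. The first assertion now follows from~\eqref{degdist}.

For the second assertion, apply the automorphism $\zeta\mapsto\zeta^5$ to $\chi$. The exponents become $\frac1{12}(11,11,10,10,6)$, with sum $4$, so the conjugate Hermitian form is definite. By~\cite[\S12]{DM}, $\Gamma$ is then an arithmetic lattice defined by a Hermitian form on $K^3$ which is indefinite at exactly one real place of $\Q(\sqrt3)$. Since the rank is odd, such a form can be scaled so that its determinant is $1$ modulo norms. Its signatures are then determined, up to an automorphism of $K$. Hermitian forms over $K$ are classified by rank, determinant and signatures (Landherr's theorem, see~\cite[Chapter~10]{Scharlau}). So all the lattices defined by such forms are commensurable with $\Gamma$. The fundamental group of the Cartwright--Steger surface is one of them~\cite{CS}.
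\hfill$\Box$


\section{More properties of the family}\label{more}

\subsection{Characteristic polynomials}

For $\gamma\in\Gamma$ we denote by $\ell(\gamma)$ its translation length on $\hc$. The degree estimate can be read from conjugacy invariants.

\begin{cor}
There is $c>0$ with the following property. If $\gamma\in\Gamma$ and $\beta\in B$ is a lift of $\gamma$, then some coefficient of the characteristic polynomial of $\widetilde\rho(\beta)$ has degree at least $c\,\ell(\gamma)$ in $t$. In particular, this polynomial depends on $t$ whenever $\gamma$ has infinite order.
\end{cor}

\noindent{\it Proof.}
Let $g=\widetilde\rho(\beta)$, and let $\delta$ be the largest degree of a coefficient of its characteristic polynomial. The Cayley--Hamilton theorem and induction on $n$ give $\deg g^n\leq n\delta+O(1)$. On the other hand $d(o,\gamma^no)\geq n\ell(\gamma)$. So Theorem~\ref{B} gives $\deg g^n\geq cn\,\ell(\gamma)-O(1)$, with $c>0$ independent of $\gamma$. Divide by $n$ and let $n$ tend to infinity. Finally, elements of infinite order in a cocompact lattice have $\ell(\gamma)>0$.
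\hfill$\Box$


\subsection{Positive residue characteristic}

\begin{main}
For every prime $p$ there is a complete discretely valued field $k$, of characteristic $0$ and residue characteristic $p$, such that $\Gamma$ has a faithful undistorted action on the building of $\PGL_6(k)$.
\end{main}

\noindent{\it Proof.}
Extend the $p$-adic absolute value to $K$. For an integer $J\geq1$, let $k$ be the completion of $K(t)$ for the Gauss absolute value
$$\Big|\sum_i b_it^i\Big|=\max_i|b_i|_p\,p^{Ji}.$$
This field is discretely valued and has residue characteristic $p$. We show that $\rho:\Gamma\to\PGL_6(k)$ has the required property when $J$ is large.

Choose an integer $m\geq1$ such that $m\widetilde\rho(s)$ has entries in $\Z[\zeta][t]$ for every $s$ in a finite symmetric generating set of $B$. Let $\gamma\in\Gamma$ have length $n$, and let $\beta\in B$ be a lift of length $n$. The coefficients of the entries of $m^n\widetilde\rho(\beta)$ are algebraic integers. All their conjugates have modulus at most $C_1^n$, for a constant $C_1\geq1$. If $b$ is such a coefficient and $b\neq0$, then
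$$|b/m^n|_p\ \geq\ |b|_p\ \geq\ |N_{K/\Q}(b)|_p\ \geq\ C_1^{-4n}.$$
Apply this to a coefficient of top degree. We find an entry of $\widetilde\rho(\beta)$ whose absolute value in $k$ is at least $p^{J\deg\rho(\gamma)}C_1^{-4n}$. The determinant of $\widetilde\rho$ is a homomorphism $B\to K^*$, so $|\det\widetilde\rho(\beta)|_p\leq C_2^{6n}$ for a constant $C_2\geq1$. Neither constant depends on $J$.

By~\eqref{dist} and Theorem~\ref{B},
$$\log|\varpi|^{-1}\cdot d(x_0,\rho(\gamma)x_0)\ \geq\ J(cn-C)\log p-n\,(4\log C_1+\log C_2).$$
The coefficient of $n$ on the right is positive when $J$ is large.
\hfill$\Box$

\medskip

The residue field of $k$ is a field of rational functions over a finite field, so this building is not locally finite either.


\end{document}
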